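# The Exact Threshold for Percolation Under Unattenuated Local Dependence in High Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** A bond percolation model is 1-independent if edge sets with no common vertex are independent. Edges that meet may depend on each other arbitrarily. Such models arise routinely from renormalization, yet the edge probability that forces them to percolate has not been determined for any lattice $\mathbb Z^d$ with $d\ge2$. We show that it is exactly $4-2\sqrt3$ for every sufficiently large $d$. This proves a conjecture of Falgas-Ravry and Pfenninger. The best published upper bound in high dimensions was $0.5847$. In two steps of the proof, a sparse set of exceptional pairs is separated from the remaining pairs. We combine these steps with a Ramsey limit and a multiscale convexity argument.

## 1 Introduction

Renormalization is a standard way to prove that a random graph has an infinite cluster. Blocks of the original model become vertices of a lattice, and two blocks are joined when some local event occurs. Edges at the same block use the same randomness, and their dependence does not weaken as the blocks grow.

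We call a random subgraph a *$p$-model* if it meets two conditions.

**(A1)** (Dependence restricted to shared vertices) Edge sets with no common vertex are independent.

**(A2)** (Inclusion probabilities) Every edge is open with probability at least $p$.

Let $p_{\max}(G)$ be the supremum of those $p$ for which some $p$-model on $G$ almost surely has only finite clusters. Falgas-Ravry and Pfenninger (2023) conjectured that $p_{\max}(\mathbb Z^d)=4-2\sqrt3$ for some finite $d$. We prove this conjecture.

Williams and Savitsky (2018) treat a similar form of dependence among sample inclusion indicators. They divide the $N^2$ pairs of units into $O(N)$ pairs, whose dependence is unrestricted, and a remainder, whose joint probabilities nearly factor. The first group contributes only $O(1/N)$ to a normalized second moment. A similar division appears twice in our proof. In Lemma A2 it produces large clusters. In Proposition 2 it shows that an inequality which is natural at infinite degree holds with no error at a fixed finite degree.

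### 1.1 Motivating Example: Nested Shells

Throughout, put
$$p_*=4-2\sqrt3,\qquad \theta=\tfrac{3-\sqrt3}{2},\qquad \beta=\sqrt3-1 .$$
Then $\theta^2+(1-\theta)^2=\beta^2=p_*$ and $\theta\beta=1-p_*$.

The following model is due to Day, Falgas-Ravry and Hancock (2020). Give the vertices $x\in\mathbb Z^d$ independent states according to $\|x\|_\infty$ modulo 6.

| Shell | 0 | 1 | 2 | 3 | 4 | 5 |
|---|---|---|---|---|---|---|
| State | 1 | 1 w.p. $\theta$, else 0 | 0 w.p. $\beta$, else $\star$ | 0 | 0 w.p. $\theta$, else 1 | 1 w.p. $\beta$, else $\star$ |

Open an edge if its ends share a state in $\{0,1\}$, or if it joins two shells and its outer end has state $\star$. The identities above show that this is a $p_*$-model. A vertex in state $\star$ has at most one open edge, so no cluster contains both a 0 and a 1. Shell 0 blocks one state and shell 3 blocks the other. All clusters are therefore finite, and $p_{\max}(\mathbb Z^d)\ge p_*$.

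A matching upper bound in a fixed dimension must establish two things:

- A flat interface like that between shells 1 and 2 leaks as soon as $p>p_*$, however small the excess.
- Any arrangement of interfaces that blocks percolation contains large flat pieces.

### 1.2 Review of Methods to Account for Dependent Edges

Balister, Bollobás and Walters (2005) proved $p_{\max}(\mathbb Z^2)\le0.8639$. Balister and Bollobás (2012) determined the threshold for trees and asked for $\lim_d p_{\max}(\mathbb Z^d)$. Balister, Johnston, Savery and Scott (2022) showed that this limit is at most $0.5847$, and that $0.5551<p_{\max}(\mathbb Z^2)\le0.8457$.

The closest work is that of Falgas-Ravry and Pfenninger (2023), who proved $p_{\max}(\mathbb Z^2\times K_n)\to p_*$. They identified $p_*$ as the threshold for joining the largest components of two cliques linked by a matching. Step 1 of Lemma A5 is a bipartite version of their computation, with a description of the equality case. Their argument needs pseudorandom fibers, which $\mathbb Z^d$ does not supply, and its fibers grow as $p\downarrow p_*$.

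We also borrow Kingman's (1978) description of exchangeable partitions. The decomposition of rare defects into islands follows Gács (1986) and Bravyi and Haah (2013). Our geometric problem resembles polluted bootstrap percolation (Gravner and Holroyd, 2019).

Section 2 describes the renormalization, and Section 3 presents the main result. Sections 4 and 5 give an example and an application, and Section 6 concludes. The enabling results are proved in the appendices.

## 2 Fiber Cores to Account for Dependent Edges

Let $Q(X)$ be the graph on the finite subsets of $X$ in which two sets are adjacent when they differ in one element. Put $Q_n=Q(\{1,\dots,n\})$. We work in $\mathbb Z^D\times Q_n$, a subgraph of $\mathbb Z^{D+n}$.

A point $z\in\mathbb Z^D$ is a *site*, and $\{z\}\times Q_n$ is its *fiber*. Distances between sites use the sup norm, with balls $B(z,r)$. Adjacent sites are nearest neighbors.

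Each site will receive a deterministic set of *test vertices* in its fiber. Its *core* $M_z$ is the open cluster of the fiber that contains more than half of them, if there is one. For adjacent sites, $u\leftrightarrow v$ means that both cores exist and are joined within the two fibers.

**Proposition 1.** For every $D$ and $\eta>0$ there is $n$ with the following property. For every $p_*$-model on $\mathbb Z^D\times Q_n$, one can choose test vertices, and deterministically label each site *poor* or *rich*, so that:

1. Each core exists with probability at least $1-\eta$.
2. If $u,v$ are adjacent and have the same label, then $\Pr(u\leftrightarrow v)\ge1-\eta$.
3. Let $uv$ and $u'v'$ be lattice edges with $u,u'$ poor and $v,v'$ rich. Suppose that $u'\ne u$ and $u'$ is adjacent to $v$. With probability at least $1-\eta$, the cores of $u,v$ or the cores of $u',v'$ exist and are joined within the fibers of these sites.
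4. Let $u$ be poor and $v$ a rich neighbor with $\Pr(u\leftrightarrow v)<1-\eta$. Let $w$ be the fiber coordinate of a test vertex at any site of $B(u,1)$. Then
$$\Pr\{(u,w)\in M_u\}\ge\theta-\eta,\qquad \Pr\{(v,w)\in M_v\}\ge\beta-\eta .$$

The proof is in Appendix A. Poor and rich sites play the roles of shells 1 and 2.

## 3 Percolation Above the Threshold

### 3.1 Marks, defects and barriers

A *marked $p$-model* also gives each vertex a random binary mark. We require the marks and edges of vertex-disjoint subgraphs to be independent. Divide $Q_{m+2}$ into two opposite facets, called bottom and top.

**Proposition 2.** There are $m$ and $\varepsilon_0>0$ such that, for every $p>p_*$, some $\delta\in(0,1)$ has the following property. Consider a marked $p$-model on $Q_{m+2}$. Suppose that each bottom vertex is marked with probability at least $\theta-\varepsilon_0$, and each top vertex with probability at least $\beta-\varepsilon_0$. Then, with probability at least $\delta$, an open path joins a marked bottom vertex to a marked top vertex.

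The proof is in Appendix B. The constants $m$ and $\varepsilon_0$ do not depend on $p$.

Next let $\mathcal D_0\subset\mathbb Z^D$ be a set of *bad* sites. Put $L_j=1000^{j+1}$ and
$$\mathcal D_{j+1}=\{x\in\mathcal D_j:\ L_j<|x-y|\le100L_j\text{ for some }y\in\mathcal D_j\}.$$
The set $\mathcal D_j\setminus\mathcal D_{j+1}$ splits into *islands* of diameter at most $L_j$, at mutual distance greater than $100L_j$. A site is *$j$-safe* if its distance from $\mathcal D_h$ exceeds $5L_h$ for every $h<j$.

Given $\chi:\mathbb Z^D\to\{0,1\}$, call an edge *cut* if $\chi$ differs at its ends. We impose one condition.

**(R)** In a unit square with no bad corner, every cut edge joins a poor site to a rich site. There are either no cut edges, or exactly two whose poor ends coincide, or exactly two opposite ones whose poor ends are adjacent.

A *level-$j$ barrier* is a coordinate unit vector $e$ together with a $(D-1)$-dimensional cube $F\subset B(0,2L_{j+2})$ of side $L_{j-1}$, perpendicular to $e$. For some $i\in\{0,1\}$, every $j$-safe $y\in F$ must satisfy
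$$y-e\text{ is poor},\qquad y\text{ is rich},\qquad \chi(y-e)=i,\qquad \chi(y)=1-i .$$

**Proposition 3.** Let $D\ge3$ and $J\ge1$. Suppose that $\mathcal D_j$ misses $B(0,2L_{j+2})$ for all $j\ge J$. Suppose that $\chi$ has finite support, satisfies (R), and equals 1 on $B(0,L_{J+1})\setminus\mathcal D_0$. Then $\chi$ has a level-$j$ barrier for some $j\ge J$.

This deterministic statement is proved in Appendix C.

### 3.2 Main result

**Theorem 1.** There is $d_0$ such that, for every $d\ge d_0$ and $p>4-2\sqrt3$, every $p$-model on $\mathbb Z^d$ almost surely has an infinite cluster. Consequently,
$$p_{\max}(\mathbb Z^d)=4-2\sqrt3\qquad\text{for all }d\ge d_0 .$$

*Proof.* Take $m,\varepsilon_0$ from Proposition 2 and put $D=m+4$. Choose $\eta$ small in terms of $D$ and $\varepsilon_0$. Take $n$ from Proposition 1, and put $d_0=D+n$. None of these choices depends on $p$. Now fix $p>p_*$, the corresponding $\delta$, and a $p$-model on $\mathbb Z^D\times Q_n$.

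*Step 1: defects.* Call $z$ bad if an event in parts 1–3 of Proposition 1 fails for some sites in $B(z,1)$. By induction, the event $\{z\in\mathcal D_j\}$ is determined by the fibers within distance $L_j/9$ of $z$. Hence $q_j=\sup_z\Pr(z\in\mathcal D_j)$ satisfies $q_{j+1}\le(201L_j)^Dq_j^2$, and so
$$q_j\le(C_D\eta)^{2^j}.$$
For small $\eta$, every site is therefore $j$-safe with probability at least $3/4$, for every $j$. By Borel–Cantelli, almost surely
$$\mathcal D_{\lfloor j/2\rfloor}\cap B(0,3L_{j+2})=\emptyset\quad\text{for all large }j. \tag{1}$$

For a union $\mathcal C$ of open clusters, set $\chi_{\mathcal C}(z)=1$ if $M_z$ exists and lies in $\mathcal C$, and $\chi_{\mathcal C}(z)=0$ otherwise. Parts 1–3 of Proposition 1 show that every $\chi_{\mathcal C}$ satisfies (R).

*Step 2: almost surely, for all large $j$, no $\chi_{\mathcal C}$ has a level-$j$ barrier.* Choose $r$ with $\sum_{h\ge r}(20L_h)^Dq_h\le\delta/2$, and put $\ell=L_r$. Fix a large $j$ and a candidate $(e,F)$, and write $j'=\lfloor j/2\rfloor$. Under (1), a $j'$-safe site of $F$ is $j$-safe.

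A *piece* is a translate $P\subset F$ of $\{0,1\}^{m+1}\times[-\ell,\ell]^2$. Its *centers* are the points corresponding to $\{0,1\}^{m+1}\times\{0\}$. For each piece we find an event of probability at least $\delta/2$, determined by fibers within distance $6L_{j'}$ of $P$, that rules out $(e,F)$ for all $\mathcal C$.

- If some $y\in P$ is not rich, or has $y-e$ not poor, use the event that $y$ is $j'$-safe.
- If some center $y$ has $\Pr(y-e\leftrightarrow y)\ge1-\eta$, use the event that $y$ is $j'$-safe and $y-e\leftrightarrow y$.

In the remaining case, part 4 of Proposition 1 applies to every pair $(y-e,y)$ with $y$ a center, using one common $w$. The vertices $(y-e,w)$ and $(y,w)$ form the bottom and top of a copy of $Q_{m+2}$.

Each such vertex $(c,w)$ has its own square of sites, $c+[-\ell,\ell]^2$, and these squares are disjoint. Mark $(c,w)$ if it lies in $M_c$ and a path of $\leftrightarrow$ relations leads within its square from $c$ to the boundary. All sites of a square have the same label. By part 2 and the Peierls bound, such a path exists with probability $1-O(\eta)$. Here we use that a dual circuit of length $t$ crosses at least $t/4$ vertex-disjoint edges.

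Proposition 2 now applies. With probability at least $\delta/2$, a marked bottom vertex is joined to a marked top vertex, and $P$ is farther than $5L_h$ from $\mathcal D_h$ for all $r\le h<j'$. Apply Lemma C1 to the two paths of sites, shifting the bottom path by $e$. It gives $j'$-safe sites $y,y'\in F$ such that $M_{y-e}$ and $M_{y'}$ lie in one cluster. This rules out the barrier.

For large $j$, the cube $F$ contains $2^j$ pieces far enough apart that their events are independent. There are $O(L_{j+2}^D)$ candidates, and $\sum_jL_{j+2}^D(1-\delta/2)^{2^j}<\infty$. Step 2 follows.

*Step 3.* Take $J$ so large that (1) and Step 2 hold for all $j\ge J$. Let $\mathcal C$ be the union of the clusters meeting $B(0,L_{J+1})\times Q_n$. If $\mathcal C$ were finite, Proposition 3 would give a barrier. Hence one of these finitely many clusters is infinite. The lower bound was given in Section 1.1. ∎

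Only the crossing probability $\delta$, and the scales built from it, depend on $p-p_*$. This is why a single dimension suffices.

## 4 Example: Shells with Sprinkled Edges

In the model of Section 1.1, open each closed edge independently with probability $s>0$. This gives a $p$-model with $p=p_*+s(1-p_*)$, so it percolates for $d\ge d_0$. On any fixed finite set of edges, it agrees with the original model with probability tending to 1 as $s\downarrow0$. Thus $\delta$ must tend to zero as $p\downarrow p_*$. Percolation comes from the growing area of the shells, which is the feature that Proposition 3 recovers in a general model.

## 5 Application to Renormalization Arguments

Suppose a block construction produces a 1-independent model on $\mathbb Z^d$ with $d\ge d_0$. To prove that it percolates, it suffices to verify a uniform lower bound greater than $4-2\sqrt3=0.535898\ldots$ for its edge probabilities. No smaller constant works in any dimension. Theorem 1 also shows that the sequence $p_{\max}(\mathbb Z^d)$, whose limit Balister and Bollobás asked for, is eventually constant.

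## 6 Conclusions

The nested shell model is exactly extremal in all sufficiently high dimensions. Our proof uses compactness and gives no numerical value for $d_0$. The planar lower bound of Balister et al. (2022) shows that $d_0\ge3$. The least admissible $d_0$ and the value of $p_{\max}(\mathbb Z^2)$ remain undetermined.

## Appendix A. Enabling Lemmas for Proposition 1

### A.1 Seeds in homogeneous models

Let $X$ be a finite disjoint union of *blocks*, each ordered like $\mathbb Q$. A model is *homogeneous* if its law is invariant under bijections of $X$ that map each block increasingly onto itself. The law of finitely many edges then depends only on the order type of the elements involved.

We use the following consequence repeatedly.

**(F)** Let $X'\subset X$ be dense in every block and contain a finite set $T$. Consider the event that an open path exists, subject to constraints that refer only to elements of $T$. Almost surely on this event, a path can be chosen using only elements of $X'$.

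Indeed, an order isomorphism $X\to X'$ fixes $T$. The restricted event therefore has the same probability as the unrestricted one.

A random sequence, or a random partition of $\mathbb N$, is *spreadable* if passing to a fixed subsequence preserves its law. Ryll-Nardzewski's theorem says that a spreadable real sequence is conditionally i.i.d. (Kallenberg, 2005). In particular, if one of a spreadable sequence of events occurs, then almost surely infinitely many do. Their common probability equals their expected limiting frequency.

**Lemma A1.** Almost surely, every non-singleton class of a spreadable partition has positive frequency. For two independent spreadable partitions, almost surely every collection of pairs $(C,C')$ of non-singleton classes satisfies
$$\operatorname{freq}\Big(\bigcup(C\cap C')\Big)=\sum\operatorname{freq}(C)\operatorname{freq}(C').$$

*Proof.* Give the classes independent uniform labels. The label sequence is spreadable, hence i.i.d. given a random law, and the non-singleton classes correspond to its atoms. For two independent partitions, the pairs of labels are conditionally i.i.d. from the product law. Their empirical frequencies on the countable set of pairs of atoms converge in $\ell^1$. ∎

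Let $L(X)$ be the subgraph of $Q(X)$ on the sets of size $k$ and $k+1$. Let $L^a$ be its subgraph on the sets containing $a$. An element $s\in v$ is *removable* from $v$ in a subgraph if the cluster of $v$ there contains a vertex omitting $s$.

A *seed* at a $(k+1)$-set $y$ consists of an element $a\in y$, a two-element set $J\subset y-a$, and an increasing sequence $s=s_0<s_1<\cdots$ for each $s\in J$. Each sequence stays in the block of $s$ and below the next element of $y$. Put
$$y_t=(y\setminus J)\cup\{s_t:s\in J\},\qquad x_t=y_t-a .$$
Let $O_a$ be the event that the edge from $y$ to $y-a$ is open. Fix a small $\varepsilon>0$. The seed is *good* if
$$\Pr(O_a,\text{ and some element of $J$ is not removable from $y$ in }L^a)\le\varepsilon .$$

**Lemma A2.** If $k$ is large in terms of $\varepsilon$, then for any $y$ and any 100 homogeneous models on $L(X)$, some seed at $y$ is good for all of them.

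*Proof.* Put $\gamma=10^{-4}\varepsilon$, and first consider one model. Let $F_r(s)$ be the event that an open path of length at most $r$ leads from $y$ to a vertex omitting $s$. Let $\Delta$ be the proportion of $s\in y$ for which $F_{r+2}(s)\setminus F_r(s)$ occurs. Since $F_r(s)$ increases with $r$, we can choose $1\le r\le2\gamma^{-2}+1$ with $\mathbb E\Delta\le\gamma^2$.

Define three binary words indexed by $s\in y$:

- $\xi_s$ indicates $F_r(s)$.
- $\xi^a_s$ indicates the same event with the path confined to $L^a$.
- $\zeta^a_s$ indicates an open path of length at most $r+1$ that avoids $L^a$ and leads from $y-a$ to a vertex omitting $s$.

By (A1), $\xi^a$ and $\zeta^a$ are independent. A path of length $r$ deletes at most $r$ elements, so
$$\sum_{a\in y}(\xi_s-\xi^a_s)\le r\qquad\text{for every }s. \tag{2}$$
Thus only $O(k)$ of the $(k+1)^2$ pairs $(a,s)$ are exceptional.

Let $\mathrm d$ be normalized Hamming distance and put $\rho_a=\Pr\{\mathrm d(\xi^a,\xi)>\gamma\}$. By (2), the average of $\rho_a$ tends to zero as $k\to\infty$. On $O_a$, property (F) gives $\xi_s\le\zeta^a_s\le1_{F_{r+2}(s)}$ almost surely. Hence $\mathrm d(\zeta^a,\xi)\le\Delta$ there.

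Call a word $w$ *light* if $\Pr\{\mathrm d(\xi,w)\le4\gamma\}\le\gamma$, and *heavy* otherwise. If a fixed word $\zeta$ is within $\gamma$ of a light word, then $\Pr\{\mathrm d(\xi^a,\zeta)\le2\gamma\}\le\gamma+\rho_a$. Conditioning on $\zeta^a$ gives
$$\Pr(O_a,\ \xi\text{ light})\le\Pr(\Delta>\gamma)+\rho_a+(\gamma+\rho_a)\le2\gamma+2\rho_a .$$

Choose a maximal set of heavy words at mutual distance greater than $8\gamma$. There are fewer than $1/\gamma$ of these centers. When $\xi$ is heavy, let $\hat\xi$ be a center within $8\gamma$ of it.

Group the elements of $y$ according to their entries in all centers of all the models. The number of groups is bounded independently of $k$. Discard the groups of size less than $\sqrt k$, which leaves at least half of $y$. Choose $a$ uniformly from the remaining elements, and choose $J$ uniformly from the pairs of other elements in its group.

Fix $s\in J$. We have $\hat\xi_s=\hat\xi_a$, and $O_a$ implies $\xi_a=1$. Therefore $O_a\cap\{\xi^a_s=0\}$ is contained in the union of
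$$O_a\cap\{\xi\text{ light}\},\quad\{\xi\text{ heavy},\ \xi_a\ne\hat\xi_a\},\quad\{\xi\text{ heavy},\ \xi_s\ne\hat\xi_s\},\quad\{\xi_s>\xi_s^a\}.$$
Averaged over our choice, their probabilities are at most $2\gamma+o(1)$, $16\gamma$, $16\gamma$ and $r/(\sqrt k-1)$. Summing over both elements of $J$ and all the models gives $6800\gamma+o(1)<\varepsilon$. ∎

Fix such a $k$ and put $q=p_*-\varepsilon>1/2$. For a cluster $C$, let $f(C)$ and $g(C)$ be the frequencies of $\{t:x_t\in C\}$ and $\{t:y_t\in C\}$.

**Lemma A3.** For a good seed in a homogeneous $p_*$-model, almost surely $\sum_Cf(C)g(C)\ge q$. There is a unique cluster with $f\ge q$ and $g\ge q$, which we call the *main cluster*.

*Proof.* Let $v$ be $y_0$ in $L^a$, or $x_0$ in $L(X)$. Let $E$ be the event that both elements of $J$ are removable from $v$. We claim that, almost surely on $E$, the vertex $v$ is joined to another term of its sequence.

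Suppose $v$ is joined to a fixed vertex $u$ omitting a set $I\subset v$. Move the elements of $I$ along increasing sequences that pass no element of $u\cup v$. The events that the resulting copies of $v$ are joined to $u$ are spreadable, so infinitely many occur almost surely.

Using this observation twice with $|I|=1$ shows that, on $E$, the cluster contains a vertex omitting all of $J$. Now use it with $I=J$, along a sequence of seeds shrinking to $J$. On $E$, the vertex $v$ is eventually joined to another term of each such seed. This last event is contained in $E$ and has the same probability for every seed. Fatou's lemma proves the claim.

Let $E_t$ be the event that $x_ty_t$ is open and both moved elements are removable from $y_t$ in $L^a$. Then $\Pr(E_t)\ge q$. By (F), we may determine the $E_t$ using dense ground sets whose pairwise intersections equal $y\setminus J$. That set has only $k-1$ elements, so the corresponding subgraphs are vertex-disjoint. The $E_t$ are therefore independent, and their frequency is at least $q$.

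Partition the $x_t$ by connection in $L(X)$, and the $y_t$ by connection in $L^a$. By (F), the first partition is determined outside $L^a$, so the partitions are independent. On $E_t$, the claim puts $t$ in a non-singleton class of each, and these two classes lie in one cluster. Lemma A1 gives $\sum fg\ge q$.

Some cluster $M$ thus has $f(M)\ge q$. The bound $\sum fg\le f(M)g(M)+(1-f(M))(1-g(M))$ forces $g(M)>1/2$. Hence $g(M)=\max g\ge q$. ∎

### A.2 Walls

Consider a $p_*$-model on $G=\Lambda\times Q(S\sqcup X)$ that is homogeneous in $X$. Here $\Lambda$ is a finite set of sites, and $S$ is a finite set of *special directions*. A vertex is *deep* if it contains at least $K=3k+20$ elements of $X$.

A *chart* consists of a $(k+1)$-set $y\subset X$, disjoint short intervals with irrational endpoints around its elements, and a seed in their union $X'$. Each vertex $b$ with no element in $X'$ gives a *sheet* $b+L(X')$. The sheets are vertex-disjoint. Each carries a homogeneous model whose blocks are the intervals. If the seed is good for this sheet, we call it a seed *through* $b+y$. Connection *in the chart* means connection in the subgraph induced by all the sheets.

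**Lemma A4.**

(a) In a chart, two main clusters are connected with probability 0 or 1. In each sheet, the frequencies of the main cluster and the total frequencies of the other clusters are almost surely constant.

(b) Any two seeds through a deep vertex have main clusters that are almost surely connected in $G$.

*Proof.* (a) By Lemma A1 and (F), these quantities can be computed from the even seed terms using one dense ground set. They can also be computed from the odd terms using another. Choose the two ground sets to intersect only in $y\setminus J$. Each quantity is then independent of itself.

(b) By comparison with a third seed, we may assume that the two charts have disjoint ground sets. Form the array $b+y_t+y'_{t'}$. Each row and each column has a main cluster. Each entry belongs to both of its main clusters with probability at least $2q-1>0$.

By spreadability, two given entries of a column both do so with positive probability. The main clusters of their rows are then connected in the row chart. By (a), all row clusters are almost surely connected. The same holds for the column clusters.

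All rows have the same law, as do all columns. The proportion of a large square of the array covered by row clusters is therefore at least $q-o(1)$ in probability. The same is true for column clusters. Since $q>1/2$, they meet almost surely. ∎

Say that two deep vertices have the same *class* if the main clusters of seeds through them are almost surely connected in $G$. This is a deterministic equivalence relation. A *wall* is an edge between deep vertices of different classes. By Lemma A4, main clusters of different classes are almost surely disconnected in any chart containing both.

If $v$ meets a block $Y$, choose $j<j'$ in $Y$ above $v\cap Y$. Let $\kappa(v,Y)$ be the probability that the edges from $v$ to $v+j$ and $v+j'$ are both open. From now on, $o(1)$ tends to zero with $\varepsilon$, uniformly over models.

**Lemma A5.** For small $\varepsilon$, each wall can be oriented from a *tail* $u$ to a *head* $v$ so that:

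(a) In a suitable chart, $u$ and $v$ belong to their main clusters with probabilities $\theta+o(1)$ and $\beta+o(1)$.

(b) The head $v$ is not a tail, and no neighbor of $v$ other than $u$ is a tail. In particular, $v$ meets only one wall.

(c) If the direction of the wall lies in a block $Y$, then $u\cap Y=\emptyset$.

(d) For every block $Y$ meeting $u$, we have $\kappa(u,Y)<0.31$ and $\kappa(v,Y)>0.38$.

*Proof.* Each argument below involves fewer than 100 sheets. We use one chart that is good for all of them and avoids the few elements being varied. Initially the orientation is defined by that chart.

*Step 1: the form of a wall.* In the sheet of $u$, let $\alpha$ be the frequency of the main cluster along $(x_t)$. Let $\alpha_1$ be the total frequency of the other clusters. Define $\mu,\mu_1$ in the sheet of $v$, and use primes for $(y_t)$. Lemma A3 gives
$$\alpha\alpha'+\alpha_1\alpha_1'\ge q,\qquad \mu\mu'+\mu_1\mu_1'\ge q. \tag{3}$$

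Let $s$ be the part of $\alpha_1$ joined in the chart to the opposite main cluster, and let $s_1$ be the corresponding part of $\mu_1$. The edges between the two copies of $x_t$ are independent as $t$ varies, so at most a proportion $1-p_*$ are closed. Lemma A1 yields
$$1-p_*\ge\alpha\mu+\alpha(\mu_1-s_1)+(\alpha_1-s)\mu+ss_1\ge\alpha\mu+\alpha_1\mu_1. \tag{4}$$
The second inequality uses $\alpha\ge\alpha_1$ and $\mu\ge\mu_1$. The same bounds hold with primes.

We solve these constraints at $q=p_*$. Put
$$\mathbf a=\Big(\sqrt{(\alpha+\alpha_1)(\alpha'+\alpha_1')},\ \sqrt{(\alpha-\alpha_1)(\alpha'-\alpha_1')}\Big),$$
and define $\mathbf b$ likewise from $\mu$. Both lie in the triangle $0\le x_2\le x_1\le1$. By (3), both have length at least $\sqrt{2p_*}$. By (4) and Cauchy–Schwarz, $\mathbf a\cdot\mathbf b\le2(1-p_*)$.

The arc of radius $\sqrt{2p_*}$ in this triangle has endpoints $(1,2\theta-1)$ and $(\beta,\beta)$. Their inner product is $2\theta\beta=2(1-p_*)$. Any other admissible pair has a larger inner product. After exchanging the sheets if necessary, we obtain
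$$\alpha+\alpha_1=\alpha'+\alpha'_1=1,\quad (2\alpha-1)(2\alpha'-1)=(2\theta-1)^2,\quad \mu_1=\mu_1'=0,\quad \mu\mu'=p_*.$$
Thus $\alpha\alpha'\ge\theta^2$, with equality only if $\alpha=\alpha'=\theta$. Inequality (4) and its primed version force equality, and then force $\mu=\mu'=\beta$.

By compactness, these values hold up to $o(1)$ when $q=p_*-\varepsilon$. This defines the orientation and proves (a). It also shows that no vertex is both a head and a tail.

Let $A_w$ be the event that $w$ belongs to the main cluster of its sheet. Let $R_u$ be the event that $u$ belongs to another cluster of positive frequency. Then $\Pr(R_u)=1-\theta+o(1)$. Outside an event of probability $o(1)$, we have two further facts:

- On $R_u$, the vertex $u$ is joined in the chart to the main cluster of $v$. This follows from the term $(\alpha_1'-s')\mu'$ in (4).
- The edge $uv$ is open unless $A_u\cap A_v$ occurs. Indeed, that event closes the edge and already has probability $1-p_*+o(1)$.

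*Step 2: other edges at a head.* Let $w\ne u$ be a neighbor of $v$. Let $W$ be an event determined away from the sheet of $u$. Suppose that on $W$, up to probability $o(1)$, the vertex $w$ is joined in the chart to a specified main cluster. Then
$$\Pr(vw\text{ open},\ A_v^c,\ W)=o(1). \tag{5}$$
To see this, note that one of $A_u,R_u$ joins $u$ to a class different from the specified one, up to probability $o(1)$. That event has probability at least $1/3$ and is independent of the event in (5). On their intersection $uv$ must be closed, again up to probability $o(1)$. But $uv$ is closed on $A_v^c$ with probability only $o(1)$.

If $w$ were a tail, (5) with $W=A_w$ and $W=R_w$ would show that $vw$ is closed on almost all of $A_v^c$. On $A_v$, one of $A_w,R_w$ also forces it to be closed. Its probability of being closed would be at least
$$1-\beta+\beta(1-\theta)-o(1)=p_*-o(1)>1-p_*.$$
This contradiction proves (b).

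For (c), write the wall as $\{x,x+e\}$ with $e\in Y$. If $x$ were the head, moving $e$ slightly would give a second wall at $x$. Hence $x$ is the tail. If $x$ met $Y$, choose $s\in x\cap Y$ with no element of $x$ between $s$ and $e$. Then $x-s+e$ has the same order type as $x$, so it is a second tail adjacent to $x+e$. This is impossible.

*Step 3: the statistic $\kappa$.* By (c), adding $j$ or $j'$ to $u$ or $v$ preserves its class. So $\{u+j,v+j\}$ is a wall, and by (b) its tail is $u+j$. The same holds for $j'$. The three tails $u,u+j,u+j'$ lie in disjoint sheets. Up to probability $o(1)$, both edges among them can be open only if all three satisfy $A$ or all three satisfy $R$. Hence
$$\kappa(u,Y)\le\theta^3+(1-\theta)^3+o(1)<0.31.$$

For $w=v+j$, consider the event $A_w$, and the events that $w$ has an open edge to $u+j$ and that $A_{u+j}$ or $R_{u+j}$ occurs. These three events cover probability $1-o(1)$, and (5) applies to each. Thus $\Pr(vw\text{ open},A_v)\ge p_*-o(1)$.

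Let $\rho$ be the frequency of open edges from $v$ to $v+j$ along an increasing sequence of $j$. By spreadability and Cauchy–Schwarz,
$$\kappa(v,Y)=\mathbb E\rho^2\ge\frac{(\mathbb E[\rho;A_v])^2}{\Pr(A_v)}\ge\beta^3-o(1)>0.38.$$

Since $\kappa$ is defined without a chart, the orientation is independent of the chart used. A chart suitable for two blocks shows that it is also independent of $Y$. ∎

Call a deep vertex *enclosed* if it is the tail of a wall within its own fiber. Heads are not enclosed.

**Lemma A6.** All non-enclosed deep vertices over a site $z$ have one class, denoted $[z]$. If $z,z'$ are adjacent and $[z]\ne[z']$, then all edges between their deep vertices are walls, with the same orientation.

*Proof.* Let $u\to v$ be a wall, and let $u_1$ be a deep neighbor of $u$ in the same class. Suppose that one of $uv,uu_1$ lies in a fiber, and let $v_1$ complete the square. By Lemma A5(c), $v_1$ is deep. By Lemma A5(b), $v_1$ has the class of $v$ and is not a tail. Thus $u_1\to v_1$ is a parallel wall. In particular, the two ends of a non-wall edge are either both enclosed or both non-enclosed.

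Take two non-enclosed vertices in a fiber. Adding elements of $X$ to them crosses no wall, by Lemma A5(c). We may therefore assume that they differ only in special directions. A non-enclosed vertex meets at most one wall. While they differ in at least two directions, we can move one toward the other along a non-wall edge. The final edge joins two non-enclosed vertices, so it is not a wall either.

Now suppose $[z]\ne[z']$. Take a non-enclosed $w$ over $z$ and its neighbor $w'$ over $z'$. Their edge must be a wall. If $w'$ were enclosed by a wall to $w'+e$, then $w$ and $w'+e$ would both be heads. Each would have the class of $w+e$, giving $[z]=[z']$.

So neither end is enclosed, and the tail meets no wall in its fiber. The first paragraph now propagates the wall throughout the deep part of that fiber, which is connected. ∎

### A.3 Proof of Proposition 1

Choose $\varepsilon$ small in terms of $\eta$, then $k$ and $K$ as above, and then a large number $N$ of test vertices.

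We use the product Ramsey theorem (Graham, Rothschild and Spencer, 1990). Given finitely many sufficiently large sets, color the tuples of their subsets of prescribed sizes with finitely many colors. Then the sets can be shrunk to any prescribed size so that the color is constant.

Fix an integer $t$, and take $t\ll N_1\ll N_2\ll n$. Divide the fiber directions into $20^D$ equal groups, assigned to sites modulo 20. Let $b$ be a direction, or the symbol 0 meaning no direction. Consider a $(K+2)$-set of other directions, with first $K$ elements $T$. Call it *strong at $(z,b)$* if the edges from $(z,T+b)$ in its last two directions are both open with probability at least $0.35$.

Call $z$ *rich* if, for some $b(z)$, its group contains an $N_1$-set $Y_z$ all of whose $(K+2)$-subsets are strong at $(z,b(z))$. Otherwise call $z$ *poor*, put $b(z)=0$, and take any $N_2$-set $Y_z$ in its group. Say that sites are *near* if their distance is at most 8. Delete from $Y_z$ the directions $b(z')$ of near sites.

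We shrink these sets in two stages. Each set takes part in a bounded number of Ramsey applications, each involving boundedly many sets. Each stage can therefore be performed in a bounded number of rounds.

1. Shrink the sets of poor sites, keeping at least $N_1$ elements. For each poor $z$, make strength at $(z,b)$ constant on the $(K+2)$-subsets of $Y_z$. Do this for $b=0$, for every near $b(z')$, and for every element $b$ of another near set $Y_{z'}$. Since $z$ is poor, none of these subsets is strong.
2. For each $z$, consider the sites of $B(z,4)$, their special directions $b(z')$, and subsets of at most $t$ elements from each of their sets $Y_{z'}$. Shrink the sets, keeping at least $t$ elements, so that the law of the resulting subgraph depends only on the subset sizes, up to $1/t$ in total variation.

The test vertices are $(z,T_i+b(z))$, where $T_1<\dots<T_N$ are disjoint $K$-subsets of $Y_z$. Space their elements so that all gaps in $Y_z$ grow with $t$.

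Suppose that one of the four assertions fails for arbitrarily large $t$. Translate the failure to the origin. Along a subsequence, the finite combinatorial data are constant and all finite-dimensional laws converge. The limit is a homogeneous $p_*$-model as in Section A.2, with one block for each nearby site. We may restrict it to any of the sets of sites occurring in the proposition.

No test vertex is enclosed. At a rich site it has $\kappa\ge0.35$, so it is not a tail. At a poor site, a fiber wall from it would have a special direction or a direction in another block. Its head would have $\kappa>0.38$, contrary to stage 1.

Apply Lemma A6 to a single fiber. The main clusters through its test vertices are almost surely joined in that fiber. The test vertices belong to these clusters independently, each with probability at least $q$, since their sheets can be chosen disjoint. For large $N$, Chebyshev's inequality shows that this common cluster is the core with probability at least $1-\eta/10$. This gives part 1.

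If adjacent sites have different classes, Lemmas A5(d) and A6 show that the tails lie over a poor site and the heads over a rich site. This gives part 2. Lemma A5(b) then gives part 3.

For part 4, restrict to the two fibers. If $[u]=[v]$, then $u\leftrightarrow v$ with probability at least $1-\eta/5$. Otherwise, all deep vertices over $u$ are tails and all those over $v$ are heads. Their values of $\kappa$ show that neither fiber, considered alone, contains a wall. The main clusters through $(u,w)$ and $(v,w)$ are therefore joined within their own fibers to those through the test vertices. Lemma A5(a) gives the required probabilities, with error less than $\eta/2$.

Each conclusion is a lower bound, with room to spare, for an event witnessed by finitely many open edges. It therefore holds in the finite models for large $t$, a contradiction. ∎

## Appendix B. Proof of Proposition 2

We use the following second moment bound.

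**Lemma B1.** Let $E_1,\dots,E_r\subset Z$ be events. Suppose that $\Pr(E_i\cap E_j)\le\gamma\Pr(Z)$ for all but $Cr$ ordered pairs. Then
$$\sum_i\Pr(E_i)\le r\Pr(Z)\sqrt{C/r+\gamma}.$$

*Proof.* By Cauchy–Schwarz, the square of the left side is at most $\Pr(Z)\sum_{i,j}\Pr(E_i\cap E_j)$. Bound each exceptional term by $\Pr(Z)$. ∎

For fixed $p$, the admissible laws in Proposition 2 form a compact set. It suffices to show that the crossing probability is never zero. Suppose that it is zero. Write $\varepsilon=\varepsilon_0$. All implied constants below are absolute.

Write $Q_{m+2}=Q_m\times\{0,1\}^2$, with the last coordinate separating bottom from top. Identify $u\in Q_m$ with $(u,0,0)$, and put $u^*=(u,1,0)$. A prime denotes the top vertex above a bottom vertex. The edge between them is a *rung*. Let $A_x$ be the event that $x$ is marked.

A rung is closed when both ends are marked. Consequently,
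$$\Pr(A_x)=\theta+O(\varepsilon),\qquad \Pr(A_{x'})=\beta+O(\varepsilon),\qquad p=p_*+O(\varepsilon).$$
Also, a rung is closed with an unmarked end with probability $O(\varepsilon)$.

*Step 1: reaching the top without using one's own rung.* Let $C_u$ be the event that $uu^*$ and the rung at $u^*$ are open and $(u^*)'$ is marked. If $uu^*$ is open and both $u^*$ and $u'$ are marked, the rung at $u$ is closed. Hence
$$\Pr(uu^*\text{ open},A_{u^*})\Pr(A_{u'})\le\Pr(A_{u^*})(1-p).$$
It follows that $\Pr(uu^*\text{ open},A_{u^*}^c)\ge(1-\theta)^2-O(\varepsilon)$. Intersecting with the independent mark at $(u^*)'$ gives
$$\Pr(C_u)\ge\beta(1-\theta)^2-O(\varepsilon)>0.09 .$$

*Step 2: anchors.* Choose two neighbors of $u$ in $Q_m$, called its *anchors*. Let $H_u$ be the event that $u$ is marked or has an open edge to an anchor. Choose the pair to maximize
$$a_u=\Pr(H_u\mid\text{both anchors are marked}).$$
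In the top copy of $Q_m$, choose anchors for $u'$ in the same way, giving $H_{u'}$ and $b_u$.

Conditioning on marks preserves the independence of vertex-disjoint subgraphs. Put $D_u=1-p-a_ub_u$. Given that the four anchors are marked, $H_u\cap H_{u'}$ closes the rung. Therefore
$$\Pr\{\text{rung at $u$ closed},\ (H_u\cap H_{u'})^c\mid\text{anchors marked}\}\le D_u. \tag{6}$$
In particular, $0\le D_u=O(\varepsilon)$. Both $a_u-\Pr(A_u)$ and $b_u-\Pr(A_{u'})$ are nonnegative and $O(\varepsilon)$.

Delete an edge of $Q_m$ if either end is an anchor of the other, in either copy. At most $4\cdot2^m$ edges are deleted. The remaining graph has a nonempty subgraph $\Gamma$ of minimum degree at least $(m-8)/2$.

*Step 3: an inequality for each edge.* Fix $uw\in\Gamma$, and let $\Pr'$ denote conditioning on the marks of all eight anchors. Since $Q_m$ is bipartite, $H_u,H_w,H_{u'},H_{w'}$ have disjoint supports. Put $s=\Pr'(H_u,H_w,uw\text{ closed})$. We claim that
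$$\Pr{}'(uw\text{ open},H_u,H_w^c)\le s/2+O(\varepsilon)D_w. \tag{7}$$

First consider the part on which $u$ is marked. Condition on this event. Let $g_0,g_1,g_2$ be the probabilities that $w$ is unmarked and that, among its edges to $u$ and its two anchors, only the respective edge is open. Maximality of the anchors gives $g_0\le\min(g_1,g_2)$. The events defining $g_1$ and $g_2$ are disjoint, and both imply that $H_w$ holds and $uw$ is closed. This part therefore contributes at most $s/2$.

On the remaining part, $H_u\setminus A_u$ occurs and $w$ is joined to a marked bottom vertex. Intersecting with the independent event $H_{w'}$ forces the rung at $w$ to be closed. By independence and (6), this part contributes at most
$$b_w^{-1}\Pr{}'(H_u\setminus A_u)\Pr{}'(\text{rung at $w$ closed},H_w^c)=O(\varepsilon)D_w.$$
This proves (7).

Split the event that $uw$ is open according to $H_u$ and $H_w$, and use (7) in both directions. The two terms $s/2$ cancel the loss $s$ on $H_u\cap H_w$. The same argument applies on top. We obtain
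$$p\le a_ua_w+(1-a_u)(1-a_w)+O(\varepsilon)(D_u+D_w), \tag{8}$$
$$p\le b_ub_w+O(\Pr(E_{uw}))+O(\varepsilon)(D_u+D_w). \tag{9}$$
Here $E_{uw}$ is the event that the anchors of $u'$ and $w'$ are marked, $u'w'$ is open, and neither $H_{u'}$ nor $H_{w'}$ occurs.

*Step 4: dividing the pairs.* Let $Z_u$ be the event that the anchors of $u'$ are marked, $H_{u'}$ fails, and the rung at $u$ is closed. By (6), $\Pr(Z_u)\le D_u$.

The event $A_u\cap C_w$ is independent of $E_{uw}$ and has probability at least $0.05$. When they occur together, one of the rungs at $u,w$ is closed. Thus
$$\Pr(E_{uw})\le20\{\Pr(E_{uw}\cap Z_u)+\Pr(E_{uw}\cap Z_w)\}. \tag{10}$$

Let $u,v$ be distinct neighbors of $w$ in $\Gamma$. The same reasoning, now using $A_u\cap C_v$, gives
$$\Pr(E_{uw}\cap E_{vw}\cap Z_w)\le20\{\Pr(Z_u\cap Z_w)+\Pr(Z_v\cap Z_w)\}=O(\varepsilon)\Pr(Z_w).$$
The last step uses that $Z_w$ is independent of each of $Z_u$ and $Z_v$. Apply Lemma B1 at each $w$, and then use (10). With $\Sigma=\sum_{uw\in\Gamma}(D_u+D_w)$, this yields
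$$\sum_{uw\in\Gamma}\Pr(E_{uw})=O(m^{-1/2}+\varepsilon^{1/2})\,\Sigma. \tag{11}$$

*Step 5: conclusion.* Let $e_{uw}$ be the sum of the error terms in (8) and (9). By (10), it is $O(\varepsilon)$. Put $\tau(x)=(1+\sqrt{2x-1})/2$. Inequality (8) says that $(2a_u-1)(2a_w-1)\ge2(p-e_{uw})-1$, so $a_ua_w\ge\tau(p-e_{uw})^2$. Multiplying by the bound on $b_ub_w$ from (9) gives
$$(1-p-D_u)(1-p-D_w)\ge p\,\tau(p)^2-O(e_{uw}).$$

The left side is at most $(1-p)^2-0.4(D_u+D_w)$. Since $p>p_*$, we have $p\,\tau(p)^2>(1-p)^2$. Hence $D_u+D_w<Ce_{uw}$ for an absolute constant $C$. Summing and using (11) gives
$$\Sigma<C'(m^{-1/2}+\varepsilon^{1/2})\,\Sigma.$$
This is impossible for a sufficiently large absolute constant $m$ and a sufficiently small absolute constant $\varepsilon$. ∎

## Appendix C. Enabling Lemmas for the Geometry

**Lemma C1.** A lattice path of diameter at least $L_r$, farther than $5L_r$ from $\mathcal D_r$, contains an $r$-safe site.

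*Proof.* For $r=0$ there is nothing to prove. Otherwise it suffices, by induction, to find a subpath with the same properties at level $r-1$. If the path never comes within $5L_{r-1}$ of $\mathcal D_{r-1}$, use the whole path. If it does, it approaches an island. Use a subpath crossing from distance $10L_{r-1}$ to distance $20L_{r-1}$ from that island and staying between those distances. ∎

*Proof of Proposition 3.* A *form* is an antisymmetric integer function on oriented edges. Call it *convex* if, on each unit square of its domain, it is the gradient of a function $\varphi$ with the same minimum on both diagonals. Such a function obeys the *diagonal rule*: if two opposite corners have $\varphi\ge c$, then all four do.

Let $\Omega_j$ be the set of sites farther than $3L_j$ from $\mathcal D_j$. On $\Omega_j$ we construct an integer function $\chi_j$ and convex forms $\omega_j^0,\omega_j^1$ such that
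$$\nabla\chi_j=\omega_j^1-\omega_j^0.$$

Take $\chi_0=\chi$. Let $\omega_0^i$ equal 1 from the rich end to the poor end of each cut edge whose poor end has $\chi=i$. Let it vanish on all other edges. By (R), on each square its potential is constant, or is the indicator of a corner or a side. So it is convex.

*Step 1: passing to the next level.* Enlarge the bounding box of each level-$j$ island by $3L_j$, and call the union $U$. Let $U^+$ be the enlargement by one more site. For $z\in\Omega_{j+1}$, the ball $B(z,12L_j)$ meets at most one box of $U^+$, whose sides are at most $8L_j$.

The set $B(z,12L_j)\setminus U$ lies in $\Omega_j$. Its square complex is connected and simply connected, because $D\ge3$. So $\omega_j^i$ has a potential $\varphi^i$ there, and we normalize so that $\varphi^1-\varphi^0=\chi_j$.

Write $B_x=B(x,10L_j)$. For $x$ within distance 1 of $z$, put
$$\psi^i(x)=\min_{B_x\setminus U}\varphi^i.$$
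Define $\omega_{j+1}^i=\nabla\psi^i$ and $\chi_{j+1}=\psi^1-\psi^0$. These do not depend on the additive constant in the potentials. We now drop the superscript $i$.

The minimum defining $\psi(x)$ is unchanged if $U$ is replaced by $U^+$. Indeed, any $y\in B_x\setminus U$ has a coordinate outside the range of the relevant box of $U$. A two-dimensional section of $B_x$ through $y$, in two other coordinates, avoids $U$. It has a complete row and a complete column outside $U^+$. The diagonal rule spreads any lower bound from that row and column to the whole section.

To check convexity, let $e,e'$ be perpendicular unit vectors and suppose that $\psi(x),\psi(x+e+e')\ge c$. A site $y\in B_{x+e}\setminus U^+$ either lies in $B_x\cup B_{x+e+e'}$, or has $y-e\in B_x$ and $y+e'\in B_{x+e+e'}$. In the second case the square through these three sites avoids $U$, so the diagonal rule applies. In both cases $\varphi(y)\ge c$. Hence $\psi(x+e)\ge c$, and likewise $\psi(x+e')\ge c$.

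*Step 2: a nonzero form produces a barrier.* Suppose that $c=\psi(x)>\psi(x+e)$, and let $F=B_{x+e}\setminus B_x$. Some $y\in F\setminus U^+$ has $\varphi(y)<c$, while every $y\in F\setminus U^+$ has $\varphi(y-e)\ge c$. The set $F\setminus U^+$ is connected. The diagonal rule therefore gives
$$\varphi(y)<c\le\varphi(y-e)\qquad\text{for all }y\in F\setminus U^+.$$

Thus a decrease in direction $e$ at level $j+1$ forces a decrease at level $j$ across this whole face, apart from $U^+$. Iterate down to level 0, at each subsequent step following the center of the new face. All resulting edges cross one hyperplane.

The level-$h$ site in such a chain is within $L_h/50$ of its final site. The set $U^+$ at level $h$ lies within $4L_h+1$ of $\mathcal D_h$. So no chain ending at a safe site is interrupted. By the definition of $\omega^i_0$, a nonzero value of $\omega_j^i$ in $B(0,L_{j+2})$ gives a level-$j$ barrier.

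*Step 3: conclusion.* Suppose that there is no barrier at any level $j\ge J$. The ball $B(0,L_{j+2})$ lies in $\Omega_j$, and both forms vanish on it. Hence $\chi_j$ is constant on this ball, and $\chi_{j+1}(0)=\chi_j(0)$.

The construction also shows that $\chi_j(z)=c$ whenever $z\in\Omega_j$ and $\chi=c$ on $B(z,L_j)\setminus\mathcal D_0$. Therefore $\chi_J(0)=1$. For large $j$, finite support gives $\chi_j=0$ at the boundary of $B(0,L_{j+2})$, and so $\chi_j(0)=0$. This is a contradiction. ∎
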